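\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\de}{\delta}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Jup}{\mathrm{Jup}}
\newcommand{\Sun}{\mathrm{Sun}}
\newcommand{\dist}{\mathrm{dist}}

\title[Sharp density of collision orbits in the RCP3BP]{Sharp asymptotic density of collision orbits in the Restricted Circular Planar 3 Body Problem}
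\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
In the Restricted Circular Planar 3 Body Problem with mass ratio $\mu\to0$, collision orbits are $O(\sqrt{\mu\log(1/\mu)})$ dense in every compact subset of the region of planet-crossing ellipses. We prove this, and we prove that the rate cannot be improved in any open set. In particular, collision orbits are not dense in any open set independent of $\mu$. We also show that, on a compact range of Jacobi constants below $2$ and for each small $\mu$, the orbits colliding with the small primary are nowhere dense.
\end{abstract}
\maketitle

\section{Introduction}

A solution of the Newtonian 3 body problem either exists for all time or ends at a collision. The solutions of the first kind were classified by Chazy \cite{Cha} according to their final motions. This paper is about how the solutions of the second kind are distributed in phase space.

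\subsection{How frequent are collisions?}
Collision orbits have measure zero \cite{Sa,FK}, but this says nothing about their closure. The following question is due to Alekseev \cite{Al}, and is traced back to Siegel in \cite{GKZ}.
\medskip

\noindent{\bf Question} {\it Are collision orbits dense in some open subset of the phase space?}
\medskip

The expectation that they are is known as Alekseev's conjecture. It is listed as open in the recent papers \cite{GLS,Pa}. Invariant tori punctured by collisions were constructed by Chenciner and Llibre \cite{CL} and by F\'ejoz \cite{Fe}. Orbits with repeated close encounters were studied by Bolotin and MacKay \cite{BM} and by Guardia, Lamas and Seara \cite{GLS}, among others.

The closest earlier work is that of Guardia, Kaloshin and Zhang \cite{GKZ} on the restricted problem with small mass ratio $\mu$. They ask whether collision orbits are dense in an open set \emph{independent of $\mu$}. They prove that these orbits are $O(\mu^{1/20})$ dense in such a set, and they point out that the exponent can be raised to any number below $1/17$. We know of no later improvement. Here we find the exact order of the density and answer their form of the question in the negative.

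\subsection{Restricted Circular Planar 3 Body Problem (RCP3BP)}
The Sun and Jupiter have masses $1-\mu$ and $\mu$ and move on circles. Put $P=(1,0)$, $x^\perp=(-x_2,x_1)$ and $x\wedge y=x_1y_2-x_2y_1$. In the rotating frame, a massless Asteroid has Hamiltonian
\begin{equation}\label{eq:H}
H_\mu(x,y)=\frac{|y|^2}{2}-x\wedge y-\frac{1-\mu}{|x+\mu P|}-\frac{\mu}{|x-(1-\mu)P|}
\end{equation}
and Jacobi constant $J=-2H_\mu$. Let $\cC_\mu^\Jup$ and $\cC_\mu^\Sun$ be the sets of initial conditions whose forward orbit ends at Jupiter and at the Sun, and let $\cC_\mu$ be their union.

We call the orbits of $H_0$ \emph{Kepler orbits}. Let $\cV$ be the set of points whose Kepler orbit is a nondegenerate ellipse crossing the unit circle transversally. In Delaunay coordinates (Appendix \ref{app:Del}), with $e$ the eccentricity,
\[
\cV=\left\{0<|G|<L,\quad L^2(1-e)<1<L^2(1+e)\right\}.
\]
On $\cV$ one has $-2H_0\in(-2\sqrt2,3)$. The open sets of \cite{GKZ} have compact closure in $\cV$. Throughout the paper
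\[
\eps=\sqrt{\mu\log(1/\mu)}.
\]

\begin{thm}[First main result]\label{main1}
For every compact set $K\subset\cV$ there are $C,\mu_0>0$ such that the following holds for $0<\mu<\mu_0$. Every point of $K$ lies within distance $C\eps$ of a point whose orbit collides with Jupiter in time at most $C/\eps$.
\end{thm}

Neither the rate nor the region can be improved.

\begin{thm}[Second main result]\label{main2}
For every nonempty open subset $\cU$ of the phase space there are $z_0\in\cU$ and $c,\mu_0>0$ such that the following holds for $0<\mu<\mu_0$. No orbit through the ball of center $z_0$ and radius $c\eps$ has a collision, in the future or in the past. If $\cU\not\subset\overline\cV$, the radius can be taken independent of $\mu$.
\end{thm}

\begin{cor}
If $\cU$ is nonempty, open and has compact closure in $\cV$, then for small $\mu$
\[
c\sqrt{\mu\log(1/\mu)}\ \le\ \sup_{z\in\cU}\dist(z,\cC_\mu)\ \le\ C\sqrt{\mu\log(1/\mu)}.
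\]
For any fixed nonempty open subset of the phase space, $\cC_\mu$ fails to be dense in it for all sufficiently small $\mu$.
\end{cor}

One may still hope for density in an open set that depends on $\mu$. We exclude this on a large range of energies.

\begin{thm}[Third main result]\label{main3}
Let $\cI\subset(-\infty,2)$ be a compact interval. For all sufficiently small $\mu>0$, the set $\cC_\mu^\Jup\cap\{J\in\cI\}$ is nowhere dense in the phase space. If $\cI\subset(-\infty,0)$, the same holds for $\cC_\mu\cap\{J\in\cI\}$.
\end{thm}

\begin{rmk}
We do not settle the Question completely for fixed $\mu$. For open sets depending on $\mu$, our argument does not cover collisions with Jupiter when $J\ge2$, or with the Sun when $J\ge0$. We make no claim about the non-restricted problem.
\end{rmk}

\noindent{\bf Scheme of the proof of Theorem \ref{main1}:}
\begin{enumerate}
\item {\sf (Far from collision)} Each crossing of the unit circle has a phase $\xi$, and the Kepler orbit hits Jupiter when $\xi\in\Z$. A crossing with $\dist(\xi,\Z)\ge\eps$ changes the orbit by $O(\mu/\dist(\xi,\Z))$.
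\item {\sf (Near collision)} A continuous curve of orbits along which $\xi$ runs through $[-\eps,\eps]$ modulo $1$ contains a collision orbit.
\item {\sf (Segment density)} We iterate a segment of length $O(\eps)$, with frequencies chosen so that its close approaches are well separated. A finite descent gives a piece that runs through such an interval with no earlier close approach.
\end{enumerate}
The ideas of removing the singularity, pushing a segment forward and finishing with a continuity argument come from \cite{GKZ}. There the segment lies on a KAM torus. Our proof of Theorem \ref{main1} uses no invariant tori and needs only $C^0$ estimates on the perturbation.
\medskip

\noindent{\bf Heuristic ideas in the proofs:}
\begin{itemize}
\item {\sf (Upper bound)} A segment of length $\de$ may need $N\sim1/\de$ revolutions to reach Jupiter. Over $N$ well spaced crossings the kicks add up to $\mu N\log N$. This is below $\de$ once $\de$ is a large multiple of $\eps$.
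\item {\sf (Lower bound)} Near a resonance the averaged motion takes place in a potential well with logarithmic walls at the collision phases. We find invariant curves at height comparable to $\log(1/\mu)$ in this well. They enclose an island of width comparable to $\eps$.
\item {\sf (Fixed $\mu$)} A regularized collision reverses the velocity relative to Jupiter. For $J<2$ the relative speed exceeds Jupiter's orbital speed. So the Asteroid either arrives or leaves on a hyperbola around the Sun.
\end{itemize}
Protection from collision by a resonance is well known in astronomy, Pluto being the standard example \cite{CH}. See \cite{WM} for a numerical study of the islands, \cite{MG} for the singularities of the averaged problem, and \cite{Vi} for the linear stability of resonant periodic orbits. Theorem \ref{main2} needs invariant curves whose distance to the walls is a power of $\mu$.
\medskip

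\noindent{\bf Organization of this paper:} Section \ref{sec:2BP} treats $\mu=0$. Sections \ref{sec:far}, \ref{sec:near} and \ref{sec:segment} contain the three steps above. Theorems \ref{main2} and \ref{main3} are proved in Sections \ref{sec:islands} and \ref{sec:LC}. The appendices recall the Delaunay coordinates and prove two auxiliary lemmas. We write $\|\xi\|=\dist(\xi,\Z)$. The letters $c,C$ denote positive constants independent of $\mu$, which may change from line to line.

\section{The collision set for $\mu=0$}\label{sec:2BP}

Pass to the coordinates $(x+\mu P,\,y+\mu P^\perp)$, keep the names $(x,y)$, and drop the constant $-\mu^2/2$ from the Hamiltonian. Points move by $O(\mu)=o(\eps)$ and $J$ changes by $\mu^2$, so the theorems are not affected. The Sun is now at $0$, Jupiter is at $P$, and
\begin{equation}\label{eq:helio}
H_\mu=H_0+\mu W(x),\qquad W(x)=x_1+\frac1{|x|}-\frac1{|x-P|}.
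\end{equation}
In Delaunay coordinates $H_0=-\frac1{2L^2}-G$.

For the proof of Theorem \ref{main1}, fix $z\in K$ and put $h=H_0(z)$. We work on the level $\{H_\mu=h\}$, with $L$ in a small interval around $L(z)$. The length of this interval and all constants depend only on $K$.

For $\sigma\in\Z/2\Z$, let $\Sigma_\sigma$ be the section $\{\ell=\sigma\pi\}$ of this level. These are the perihelion and aphelion sections, and they stay at a fixed distance from both primaries. They are parametrized by $(g,L)$, and on them $G=-h-\frac{1}{2L^2}+O(\mu)$.

The Kepler orbit of energy $h$ that starts at $\ell=\sigma\pi$ with given $(g,L)$ reaches the other section at time $\pi L^3$, with $g$ decreased by $\pi L^3$. In between it crosses the unit circle exactly once. The crossing is transversal and occurs at a time $t_*=t_\sigma(L)$ and a polar angle $g+\psi_\sigma(L)$, where $t_\sigma$ and $\psi_\sigma$ are smooth. On $\Sigma_\sigma$ we use the \emph{phase} and the \emph{frequency}
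\[
\xi=\frac{g+\psi_\sigma(L)}{2\pi},\qquad \om=-L^3,
\]
and we lift $\xi$ to $\R$. For $\mu=0$ the collision set is $\{\xi\in\Z\}$, and the map from $\Sigma_\sigma$ to $\Sigma_{\sigma+1}$ is
\begin{equation}\label{eq:F0}
F^0_\sigma(\xi,\om)=(\xi+\Omega_\sigma(\om),\om),\qquad
\Omega_\sigma=\frac\om2+\frac{\psi_{\sigma+1}-\psi_\sigma}{2\pi}.
\end{equation}
Note that $\Omega_0(\om)+\Omega_1(\om)=\om$.

\begin{lem}\label{lem:dist}
The Kepler orbit $z^0(t)=(x^0(t),y^0(t))$ starting at $(\xi,\om)$ satisfies
\[
|x^0(t)-P|\ge c\,(\|\xi\|+|t-t_*|),\qquad 0\le t\le\pi L^3+c.
\]
\end{lem}
\begin{proof}
The crossing is unique and transversal, so $|x^0-P|\ge\big||x^0|-1\big|\ge c|t-t_*|$. Also $|x^0(t_*)-P|\ge4\|\xi\|$, so $|x^0-P|\ge4\|\xi\|-C|t-t_*|$. A convex combination of the two bounds gives the claim.
\end{proof}

\section{Dynamics far from collision}\label{sec:far}

\begin{lem}\label{lem:kick}
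Let $\mu$ be small and $\|\xi\|\ge\eps$. The orbit $z(t)$ of $H_\mu$ starting at $(\xi,\om)\in\Sigma_\sigma$ has no collision for $0\le t\le\pi L^3+c$, and on this interval
\begin{equation}\label{eq:close}
|z(t)-z^0(t)|\le C\mu/\|\xi\|.
\end{equation}
It meets $\Sigma_{\sigma+1}$ at a time close to $\pi L^3$. The resulting map $F_\sigma$ is continuous, and each component of $F_\sigma-F^0_\sigma$ is at most $C_0\mu/\|\xi\|$ in absolute value.
\end{lem}
\begin{proof}
We have $|z(0)-z^0(0)|=O(\mu)$. As long as $|z-z^0|\le\frac c2\|\xi\|$, with $c$ from Lemma \ref{lem:dist}, the perturbing force satisfies
\[
\mu|\nabla W(x(t))|\le C\mu\,(\|\xi\|+|t-t_*|)^{-2}.
\]
Its integral is at most $C\mu/\|\xi\|$. The Kepler vector field is uniformly Lipschitz near $z^0$, so Gronwall's inequality gives \eqref{eq:close} during this time. Since
\[
\mu/\|\xi\|\le\|\xi\|/\log(1/\mu),
\]
the bound $\frac c2\|\xi\|$ is never reached. Near $\Sigma_{\sigma+1}$ the flow is an $O(\mu)$ perturbation of the Kepler flow and is transversal to the section. This gives the remaining claims.
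\end{proof}

We shall also need a standard escape criterion. In the original coordinates of \eqref{eq:H}, define the open sets
\[
\cE^\pm=\{|x|>4,\ \pm x\cdot y>2|x|^{1/2}\}.
\]
Every Kepler hyperbola lies in $\cE^\pm$ for large $\pm t$.

\begin{lem}\label{lem:escape}
An orbit of $H_\mu$ starting in $\cE^\pm$ exists and stays in $\cE^\pm$ for all $\pm t\ge0$.
\end{lem}
\begin{proof}
Put $r=|x|$. Then $\dot r=x\cdot y/r$, and $\ddot r\ge-(r-1)^{-2}>-2r^{-2}$ for $r>4$. Hence $r$ and $\dot r^2-4/r$ both increase in $\cE^+$. The case of $\cE^-$ is symmetric.
\end{proof}

\section{Dynamics near collision}\label{sec:near}

Put $u=x-P$. Near $u=0$, the equations of \eqref{eq:helio} and the energy relation $H_\mu=h$ read
\begin{equation}\label{eq:local}
\ddot u=-2\dot u^\perp-\mu\frac{u}{|u|^3}+O(|u|),\qquad
|\dot u|^2=2h+3+\frac{2\mu}{|u|}+O(|u|^2+\mu).
\end{equation}
On $\cV$ we have $2H_0+3>0$, because this is the squared speed at a crossing.

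\begin{lem}\label{lem:convex}
For $h$ in a compact subset of $(-3/2,\infty)$ there is $\rho_0>0$ such that, for small $\mu$, we have $\frac{d^2}{dt^2}|u|^2\ge c$ whenever $0<|u|\le\rho_0$.
\end{lem}
\begin{proof}
By \eqref{eq:local},
\begin{align*}
\frac12\frac{d^2}{dt^2}|u|^2&=|\dot u|^2-\frac\mu{|u|}-2u\cdot\dot u^\perp+O(|u|^2)\\
&\ge\frac{2h+3}2+\frac{|\dot u|^2}2-2|u||\dot u|-C(|u|^2+\mu).
\end{align*}
It remains to use $\frac12|\dot u|^2-2|u||\dot u|\ge-2|u|^2$.
\end{proof}

\begin{lem}\label{lem:collision}
Let $\mu$ be small and $k\in\Z$. Consider a continuous curve in $\Sigma_\sigma$ along which $|\xi-k|\le\eps$, with $\xi=k-\eps$ at one end and $\xi=k+\eps$ at the other. Then the orbit of some point of the curve collides with Jupiter within a bounded time.
\end{lem}
\begin{proof}
Put $u^0=x^0-P$. For the points of the curve,
\[
u^0(t)=(t-t_*)\dot u^0(t_*)+O(|t-t_*|^2+\eps).
\]
Fix a small $c_1>0$ such that $|u^0|<\rho_0/2$ for $|t-t_*|\le c_1$, and such that $u^0\cdot\dot u^0\le-c$ at time $t_*-c_1$. Up to that time the Kepler orbit stays a fixed distance from $P$, so the true orbit is $O(\mu)$ close to it. Thus at time $t_*-c_1$ the true orbit is in the disc $|u|<\rho_0$, and $|u|$ is decreasing.

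Suppose that none of these orbits collides before $|u|$ stops decreasing. By Lemma \ref{lem:convex}, each of them reaches a nondegenerate minimum of $|u|^2$ within a bounded time. The state at this minimum depends continuously on the point of the curve. At the minimum $u\cdot\dot u=0$ and $u\neq0$, and $\dot u\ne0$ by \eqref{eq:local}. So $u\wedge\dot u$ does not vanish there, and its sign is constant along the curve.

We compute this sign at the two ends. There \eqref{eq:close} applies and gives $z-z^0=o(\eps)$. Hence the minimum has $|u|=O(\eps)$, and by Lemma \ref{lem:dist} it occurs at a time $t_*+O(\eps)$. For such times $\frac d{dt}(u^0\wedge\dot u^0)=O(\eps)$. Moreover,
\[
u^0(t_*)=(0,2\pi(\xi-k))+O(\eps^2).
\]
Therefore, at the minimum,
\[
u\wedge\dot u=-2\pi(\xi-k)\,\dot r_*+o(\eps),
\]
where $\dot r_*$ is the radial velocity of the Kepler orbit at its crossing. We have $|\dot r_*|\ge c$, and the sign of $\dot r_*$ depends only on $\sigma$. So the two ends give opposite signs, a contradiction.
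\end{proof}

\section{The segment density argument: proof of Theorem \ref{main1}}\label{sec:segment}

\subsection{Choice of the segment}
The following lemma is proved in Appendix \ref{app:freq}.

\begin{lem}\label{lem:arith}
Let $A\ge1$, $0<\de\le1/(4A)$ and $\om\in\R$. There are a number $\om_*$ with $|\om_*-\om|\le2A\de$ and an integer $N$ with $(4A\de)^{-1/2}<N<(A\de)^{-1}$ such that:
\begin{enumerate}
\item[(a)] $\|k\om_*\|\ge\max\{Ak\de,\frac1{2N}\}$ for $1\le k\le N/2$;
\item[(b)] for every $a\in\R$, any $N$ consecutive integers include a $k$ with $\|a+k\om_*\|\le2/N$.
\end{enumerate}
\end{lem}

Fix an integer $B\ge1+\max_\sigma\sup|\Omega_\sigma'|$, and set
\[
A=8B,\qquad \Lambda=32A,\qquad \eta=\frac1{8\Lambda+8},\qquad \de=M\eps.
\]
The constant $M\ge1$ is chosen in \eqref{eq:M} below, and $\mu$ is taken small after that.

The point $z$ lies on a Kepler arc that starts at some $(\xi_z,\om_z)$ on one of the two sections, say the one of index $\sigma$, and reaches $z$ at a time $t_z\in[0,\pi L(z)^3)$. Apply Lemma \ref{lem:arith} to $\om_z$ to get $\om_*$ and $N$. Choose $\xi_*=\xi_z+O(\de)$ with $\|\xi_*\|\ge(B+1)\de$, and consider the segment
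\[
(\xi_0(s),\om_0(s))=(\xi_*+B\de s,\ \om_*+\de s)\in\Sigma_\sigma,\qquad s\in[-1,1].
\]
On it $\|\xi_0(s)\|\ge\eps$. By Lemma \ref{lem:kick}, each of its orbits is within $O(\de)$ of $z$ at time $t_z$, and has no collision up to that time. So it suffices to find a point of the segment that collides with Jupiter after at most $n_{\max}=2(\Lambda+1)N$ half revolutions. Note that $N\le1/\eps$.

\subsection{The modified maps}
For each $\sigma$, define $\widehat F_\sigma=F_\sigma$ where $\|\xi\|\ge\eps$. On each strip $|\xi-k|\le\eps$, $k\in\Z$, define $\widehat F_\sigma-F^0_\sigma$ by linear interpolation in $\xi$ between its boundary values. Then $\widehat F_\sigma$ is continuous. Each component of $\widehat F_\sigma-F^0_\sigma$ is bounded by $C_0\mu/\max\{\eps,\|\xi\|\}$.

Put $(\xi_{n+1},\om_{n+1})=\widehat F_{\sigma+n}(\xi_n,\om_n)$, and let $\xi^0_n(s)$ be the phase obtained by using the maps $F^0$ instead. By \eqref{eq:F0} and the choice of $B$,
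\begin{equation}\label{eq:twist}
\xi^0_{2k}(s)=\xi_*+k\om_*+(B+k)\de s,\qquad \frac{d}{ds}\xi_n^0(s)\ge\frac{n+1}2\,\de.
\end{equation}
Define
\[
D_n(s)=\sum_{m<n}\frac{C_0\mu}{\max\{\eps,\|\xi_m(s)\|\}},\qquad
\Theta_n=\sum_{m<n}\Omega_{\sigma+m}(\om_*).
\]
Thus $\Theta_{m+2k}-\Theta_m=k\om_*$. We have $|\om_m-\om_0|\le D_m$, and hence
\[
|\xi_{m+1}-\xi_m-\Omega_{\sigma+m}(\om_0)|\le BD_{m+1}.
\]
Summing over $m$ gives
\begin{equation}\label{eq:dev}
|\xi_n(s)-\xi^0_n(s)|\le BnD_n(s).
\end{equation}
If $D_n(s)\le\de$, then $|\om_0(s)-\om_*|\le\de$ also gives
\begin{equation}\label{eq:incr}
|\xi_{m'}(s)-\xi_m(s)-(\Theta_{m'}-\Theta_m)|\le2B\de\,(m'-m),\qquad 0\le m<m'\le n.
\end{equation}

\begin{lem}\label{lem:drift}
There is $C_1\geq 1$, independent of $M$, such that if $M\ge C_1$ and $\mu$ is small, then $D_n(s)\le C_1\eps$ for all $n\le n_{\max}$ and $|s|\le1$.
\end{lem}
\begin{proof}
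We use induction on $n$. Suppose that $n<n_{\max}$ and $D_n\le C_1\eps\le\de$. Then $\om_0,\dots,\om_n$ stay in the domain of the maps, and \eqref{eq:incr} holds. If $m<m'\le n$ and $m'-m=2k\le N$, Lemma \ref{lem:arith}(a) gives
\[
\|\xi_{m'}-\xi_m\|\ge\|k\om_*\|-4Bk\de\ge\tfrac12\|k\om_*\|\ge\frac1{4N}.
\]
Split the indices $0,\dots,n$ into at most $2(\Lambda+1)$ blocks of at most $N$ consecutive indices, and split each block by parity. In each resulting class the phases are $\frac1{4N}$ separated modulo $1$. So the sum of $1/\max\{\eps,\|\xi_m\|\}$ over a class is at most $2/\eps+8N(1+\log N)$. Since $N\le1/\eps$,
\[
D_{n+1}\le4(\Lambda+1)C_0\,\mu\,\frac{2+16\log(1/\mu)}{\eps}\le72(\Lambda+1)C_0\,\eps.
\]
Take $C_1=\max\{1,72(\Lambda+1)C_0\}$.
\end{proof}

We now fix
\begin{equation}\label{eq:M}
M=(8BC_1+8)/\eta.
\end{equation}
By \eqref{eq:twist}, \eqref{eq:dev} and Lemma \ref{lem:drift}, for $n\le n_{\max}$ and $s'-s\ge\eta$ we have
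\begin{equation}\label{eq:mono}
\xi_n(s')-\xi_n(s)\ge\tfrac12(n+1)M\eta\eps-2nBC_1\eps\ge2\eps.
\end{equation}

\begin{lem}\label{lem:hit}
There are $n_0<n_{\max}$ and $s_0\in[-\frac12,\frac12]$ with $\xi_{n_0}(s_0)\in\Z$.
\end{lem}
\begin{proof}
By Lemma \ref{lem:arith}(b), choose $k$ with $\Lambda N\le k<(\Lambda+1)N$ and $\|\xi_*+k\om_*\|\le2/N$. Put $n_0=2k$. By \eqref{eq:dev}, we have $|\xi_{2k}-\xi^0_{2k}|\le2kBC_1\eps\le k\de/4$. By \eqref{eq:twist} and continuity, $\xi_{2k}([-\frac12,\frac12])$ contains the interval of center $\xi_*+k\om_*$ and radius $k\de/4$. Since $N^2\de>1/(4A)$, this radius is at least $\Lambda N\de/4\ge2/N$.
\end{proof}

\subsection{Back to the true flow}
The orbit found in Lemma \ref{lem:hit} may have entered the modified strips earlier. We deal with this by a descent starting from $(n_0,s_0)$.

Suppose that $\|\xi_{n_j}(s_j)\|<\eps$ and $|s_j|\le1-\eta$, and let $k_j$ be the integer nearest to $\xi_{n_j}(s_j)$. By \eqref{eq:mono},
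\[
\xi_{n_j}(s_j-\eta)<k_j-\eps,\qquad \xi_{n_j}(s_j+\eta)>k_j+\eps.
\]
So there is an interval $S_j\subset[s_j-\eta,s_j+\eta]$ on which $|\xi_{n_j}-k_j|\le\eps$, with the values $k_j-\eps$ and $k_j+\eps$ at its ends. There are two cases.
\begin{itemize}
\item We have $\|\xi_m(s)\|\ge\eps$ for all $m<n_j$ and $s\in S_j$. Then these modified orbits are true orbits up to step $n_j$. Lemma \ref{lem:collision} gives the required collision, and we stop.
\item There are $n_{j+1}<n_j$ and $s_{j+1}\in S_j$ with $\|\xi_{n_{j+1}}(s_{j+1})\|<\eps$. We continue with this pair.
\end{itemize}
In the second case the orbit of $s_{j+1}$ has phase within $\eps$ of an integer at both steps $n_{j+1}$ and $n_j$. By \eqref{eq:incr},
\[
\|\Theta_{n_j}-\Theta_{n_{j+1}}\|<2\eps+2B\de\,(n_j-n_{j+1}).
\]
Among three consecutive indices $n_j>n_{j+1}>n_{j+2}$, two have the same parity. If they differ by $2k$, then
\[
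\|k\om_*\|<4\eps+4Bk\de\le Ak\de.
\]
By Lemma \ref{lem:arith}(a), this forces $k>N/2$. Hence $n_j-n_{j+2}>N$.

Since $n_0<2(\Lambda+1)N$, the descent cannot produce an index $n_{4\Lambda+4}$. For $j\le4\Lambda+3$ we have $|s_j|\le\frac12+j\eta\le1-\eta$, so every step is legitimate. The descent therefore ends in the first case, and Theorem \ref{main1} is proved. \qed

\section{Proof of Theorem \ref{main2}}\label{sec:islands}

We use the twist theorem in the form that allows a small twist. Here $\T=\R/2\pi\Z$.

\begin{thm}[Moser {\cite[Theorems 1 and 3]{Mo}}]\label{thm:Moser}
Let $\alpha$ be smooth on $[a,b]$ with $\alpha'\ne0$. There are $k_0\in\mathbb N$ and $\de_0>0$, depending only on $\alpha$ and $[a,b]$, with the following property. Let $0<\gamma\le1$, and let
\[
(\theta,R)\mapsto\big(\theta+\gamma(\alpha(R)+f_1(\theta,R)),\ R+\gamma f_2(\theta,R)\big)
\]
be a smooth embedding of $\T\times[a,b]$ into $\T\times\R$ with $\|f_1\|_{C^{k_0}}+\|f_2\|_{C^{k_0}}\le\de_0$. If every closed curve $R=R(\theta)$ meets its image, then the map has an invariant curve of this form.
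\end{thm}

The main step is the following.

\begin{prop}\label{prop:island}
Let $z_0\in\cV$ have actions $(L_0,G_0)$ with $L_0^3$ rational, and suppose that its Kepler orbit does not pass through $P$. There is $c>0$ such that, for small $\mu$, no orbit through the ball of center $z_0$ and radius $c\eps$ has a collision.
\end{prop}

Write $L_0^3=p/q$ with $p,q$ coprime positive integers, and put $h_0=H_0(z_0)$. In this section constants may depend on $z_0$.

\subsection{The averaged potential}
Let $x^0(t;g)$ be the position along the Kepler orbit starting at $(0,g,L_0,G_0)$. This orbit has period $2\pi p$ and crosses the unit circle $2q$ times per period. Changing $g$ rotates it. So the set $Z\subset\R$ of those $g$ for which it passes through $P$ is nonempty and finite modulo $2\pi$.

Let $g_0\notin Z$ be the value of $g$ at the first perihelion of the Kepler orbit of $z_0$. Let $(g_-,g_+)$ be the component of $\R\setminus Z$ containing $g_0$. On it define
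\[
\varrho(g)=\dist(g,Z),\qquad U(g)=-\int_0^{2\pi p}W(x^0(t;g))\,dt.
\]

\begin{lem}\label{lem:U}
For $j\ge1$ we have $|U^{(j)}|\le C_j\varrho^{-j}$. There are $a_\pm>0$ such that, as $g\to g_\pm$,
\[
U'(g)=-\frac{a_\pm}{g-g_\pm}+O\Big(\log\frac1\varrho\Big),\qquad U(g)=a_\pm\log\frac1\varrho+O(1).
\]
\end{lem}
\begin{proof}
Let $t_i$ be the crossing times. Lemma \ref{lem:dist} gives
\begin{equation}\label{eq:dist2}
|x^0(t;g)-P|\ge c\big(\varrho(g)+\min_i|t-t_i|\big).
\end{equation}
The derivatives of $W$ of order $j$ are $O(|x-P|^{-1-j})$, so integration gives the first claim.

Put $s=g-g_\pm$. Up to $O(1)$, the derivative $U'$ comes from the term $1/|x-P|$ near the crossings at which $x^0(\cdot\,;g_\pm)$ hits $P$. Shift time so that one of them is at $t=0$. Let $\dot r\neq0$ and $\dot\varphi$ be the radial and angular velocities there, and put $v^2=\dot r^2+\dot\varphi^2$. Then $|x^0-P|^2$ is analytic in $(t,s)$, and its Taylor series begins with the positive definite form
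\[
Q(t,s)=\dot r^2t^2+(\dot\varphi t+s)^2=v^2\Big(t+\frac{s\dot\varphi}{v^2}\Big)^2+\frac{s^2\dot r^2}{v^2}.
\]
Hence $\partial_s|x^0-P|^{-1}=\partial_sQ^{-1/2}+O((|t|+|s|)^{-1})$. The error integrates to $O(\log(1/|s|))$. Extending the integral of the main term to $\R$ costs $O(1)$, and
\[
\int_\R\partial_sQ^{-1/2}\,dt=-\int_\R\frac{\dot\varphi t+s}{Q^{3/2}}\,dt=-\frac2{vs}.
\]
All such crossings contribute with the same sign. This gives the formula for $U'$, and the one for $U$ follows by integration.
\end{proof}

\subsection{The return map}
On the section $\{\ell=0,\ H_\mu=h\}$ we use the coordinates $(g,I)$, where
\[
G=G_h-\sqrt{\mu/\tau}\,I,\qquad G_h=-h-\frac1{2L_0^2},\qquad \tau=6\pi qL_0^5.
\]
Let $\cP$ be the return map after $q$ revolutions, with $2\pi p$ added to $g$. It preserves $dg\wedge dI$. Put $\nu=\sqrt{\mu\tau}$, and let $X=(I,-U'(g))$ be the Hamiltonian vector field of
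\[
\cH(g,I)=\tfrac12I^2+U(g).
\]

\begin{lem}\label{lem:return}
Let $\mu$ be small, $\mu^{1/5}\le d\le1$ and $|h-h_0|\le\sqrt\mu/d$. On the set $\{\varrho(g)\ge d,\ |I|\le1/d\}$ the map $\cP$ is defined and injective, the corresponding arcs have no collision, and
\[
\|\cP-\mathrm{id}-\nu X\|_{C^j}\le C_j\,\mu\, d^{-4-j}.
\]
\end{lem}
\begin{proof}
Regard $W$ as a function of $(\ell,g,L,G)$. By \eqref{eq:dist2}, it is analytic in a complex neighborhood of radius $cd$ of each Kepler orbit $(\ell,g-L_0^3\ell,L_0,G_0)$ with $\varrho(g)\ge d$. There its first derivatives are $O(d^{-2})$ and its second derivatives are $O(d^{-3})$. With $\ell\in[0,2\pi q]$ as independent variable, the equations are
\[
\frac d{d\ell}(g,L,G)=\frac{(-1+\mu\partial_GW,\ -\mu\partial_\ell W,\ -\mu\partial_gW)}{L^{-3}+\mu\partial_LW}.
\]
Take complex initial data $(g,I)$ within a small multiple of $d$ of the given set. Initially $G-G_h$ and $G-G_0$ are $O(\sqrt\mu/d)$. Since $W$ is bounded near the section, the energy relation gives
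\[
L=L_0+L_0^3(G-G_h)+O(\mu d^{-2}).
\]
While the solution stays in the complex neighborhood, $L$ and $G$ change by $O(\mu d^{-2})$. So it stays within $O(\sqrt\mu/d)$ of $(\ell,g-L_0^3\ell,L_0,G_0)$. As $\sqrt\mu/d=o(d)$, it never leaves the neighborhood. The total increments are therefore
\begin{align*}
\Delta g&=-\int_0^{2\pi q}L^3\,d\ell+O(\mu d^{-2})=-2\pi p-\tau(G-G_h)+O(\mu d^{-2}),\\
\Delta G&=-\mu L_0^3\int_0^{2\pi q}\partial_gW(\ell,g-L_0^3\ell,L_0,G_0)\,d\ell+O(\mu^{3/2}d^{-4})\\
&=\mu U'(g)+O(\mu^{3/2}d^{-4}).
\end{align*}
In the coordinates $(g,I)$ this says that $\cP-\mathrm{id}-\nu X=O(\mu d^{-4})$ on the complex domain. Cauchy's estimates give the bounds on derivatives. Injectivity follows from uniqueness of solutions.
\end{proof}

\subsection{Application of the KAM Theorem}
By Lemma \ref{lem:U}, for large $E$ the level $\{\cH=E\}$ is a single periodic orbit of $X$. Let $T(E)$ be its period. The next lemma is proved in Appendix \ref{app:AA}.

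\begin{lem}\label{lem:AA}
As $E\to\infty$, we have $T(E)\sim\sqrt2\,(g_+-g_-)E^{-1/2}$. For large $E$ there is an angle $\theta$ with $X\theta=2\pi/T(\cH)$ such that
\[
\Phi=(\theta,R),\qquad R=T(E)/T(\cH),
\]
is a diffeomorphism from $\{E/2\le\cH\le5E\}$ onto an annulus containing $\T\times[1,2]$ in its interior. The function $R$ increases with $\cH$. The derivatives of order $j$ of $\Phi$ and $\Phi^{-1}$ are bounded by $e^{C_jE}$, with $C_j$ independent of $E$.
\end{lem}

\begin{proof}[Proof of Proposition \ref{prop:island}]
Take $E=\beta\log(1/\mu)$, with $\beta>0$ small. The constants in the exponents below do not depend on $\beta$. By Lemma \ref{lem:U}, there is $C'>0$ such that
\[
\{\cH\le5E\}\subset\{\varrho\ge d,\ |I|\le1/d\},\qquad d=e^{-C'E}=\mu^{C'\beta}.
\]
If $C'\beta\le1/5$ and $\mu$ is small, Lemma \ref{lem:return} applies for all $h$ with $|h-h_0|\le\eps$.

The map $\cP$ changes $g$, $I$ and $\cH$ by at most $\sqrt\mu\,e^{CE}=\mu^{1/2-C\beta}$. For small $\beta$, Taylor's formula and Lemmas \ref{lem:U}, \ref{lem:return} and \ref{lem:AA} give
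\[
\Phi\circ\cP=\Phi+\nu\,D\Phi\cdot X+O(\mu e^{CE})
\]
in the $C^{k_0}$ norm on $\Phi^{-1}(\T\times[1,2])$. Here $D\Phi\cdot X=(2\pi R/T(E),0)$. So $\Phi\circ\cP\circ\Phi^{-1}$ has the form in Theorem \ref{thm:Moser} on $\T\times[1,2]$, with
\[
\alpha(R)=R,\qquad \gamma=\frac{2\pi\nu}{T(E)}\asymp\sqrt{\mu E},\qquad \|f_i\|_{C^{k_0}}\le\mu^{1/2-C\beta}.
\]
Fix $\beta$ so small that the last exponent is positive.

A curve $R=R(\theta)$ bounds a disc in the $(g,I)$ plane. Its image under $\cP$ is a disc of the same area, and the two discs overlap because $\cP$ is close to the identity. Neither can lie strictly inside the other, so their boundaries meet. Theorem \ref{thm:Moser} now gives an invariant curve. It bounds a disc that contains $\{\cH<E\}$ and is mapped onto itself. By Lemma \ref{lem:return}, the orbits through this disc have no collision at any time.

Finally, let $|z-z_0|\le c\eps$ and $h=H_\mu(z)$. The Kepler orbit of $z_0$ avoids both primaries. So the orbit of $z$ reaches $\{\ell=0\}$ within a bounded time, at a point where
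\[
|g-g_0|+|G-G_0|+|h-h_0|\le Cc\,\eps.
\]
Since $G_h-G_0=h_0-h$, at this point $\cH\le U(g_0)+1+Cc^2\log(1/\mu)$. If $c$ is small, then $\cH<E$ and $|h-h_0|\le\eps$. So the point lies in an invariant disc.
\end{proof}

\subsection{End of the proof}
The points $z_0$ of Proposition \ref{prop:island} are dense in $\cV$. This proves Theorem \ref{main2} when $\cU\subset\overline\cV$.

Otherwise $\cU\setminus\overline\cV$ is open and nonempty. It contains a point $z_0$ with $G\ne0$ whose Kepler orbit is of one of two types.

\noindent{\bf A hyperbola that misses $P$.} This orbit enters $\cE^+$ and $\cE^-$ without meeting a primary. For small $\mu$ the same holds for the orbits through a fixed ball around $z_0$, and Lemma \ref{lem:escape} applies.

\noindent{\bf A noncircular ellipse disjoint from the unit circle.} For $h$ near $H_0(z_0)$, consider the return map to $\{\ell=0,\ H_\mu=h\}$ on a fixed annulus around $L=L(z_0)$. It is $O(\mu)$ close in $C^{k_0}$ to $(g,L)\mapsto(g-2\pi L^3,L)$. It preserves $\oint G\,dg$, so every curve $L=L(g)$ meets its image. Apply Theorem \ref{thm:Moser} with $\gamma=1$ to a fixed annulus on each side of $L(z_0)$. The two invariant curves confine the orbits through a fixed ball around $z_0$, and keep them away from both primaries. \qed

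\section{Levi-Civita regularization: proof of Theorem \ref{main3}}\label{sec:LC}

We recall the regularization of \cite{LC}. Write the position relative to a primary of positive mass as $\zeta^2$, with $\zeta\in\mathbb C$, and change time by $dt=|\zeta|^2ds$. On each energy level the equations become analytic near $\zeta=0$. They depend analytically on the energy and on $\mu$, and $d\zeta/ds\neq0$ when $\zeta=0$. This has three consequences.
\begin{itemize}
\item An orbit continues through a collision, and it leaves the primary tangent to the ray along which it arrived.
\item The continued orbits depend continuously on their initial conditions.
\item Near a collision orbit, the initial conditions that collide during the same passage form a hypersurface.
\end{itemize}

Given $\rho_1>0$ and a collision at $t=0$, call the half orbit $\pm t>0$ \emph{escaping} if it has no collision, it enters $\cE^\pm$, and its distance to the primary involved has no local minimum with value below $\rho_1$.

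\begin{lem}\label{lem:half}
Let $\cI\subset(-\infty,2)$ be compact. There are $\rho_1,\mu_0>0$ such that, for $0<\mu<\mu_0$ and $J\in\cI$, every collision with Jupiter has at least one escaping half orbit. If $\cI\subset(-\infty,0)$, the same holds for collisions with the Sun.
\end{lem}
\begin{proof}
If not, there is a sequence of counterexamples with $\mu\to0$ and $\rho_1\to0$. We pass to subsequences freely, and assume that $J\to J_*\in\cI$.

\noindent{\bf Collisions with Jupiter.} Let $\mathbf n=(n_1,n_2)$ be the unit vector of the collision ray. The symmetry $(x_1,x_2,t)\mapsto(x_1,-x_2,-t)$ exchanges the two half orbits and changes the sign of $n_2$. So we may assume that $\mathbf n\to\mathbf n^*$ with $n^*_2\ge0$. We show that the forward half orbit is eventually escaping.

At the collision $u\cdot\dot u$ and $u\wedge\dot u$ tend to zero. By Lemma \ref{lem:convex}, $|u|$ increases until it reaches $\rho_0$, and meanwhile $|u|\ge ct$. By \eqref{eq:local},
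\[
\frac d{dt}(u\wedge\dot u)=-\frac d{dt}|u|^2+O(|u|^2).
\]
So $u\wedge\dot u=O(|u|^2)$, and $u/|u|$ turns at a bounded rate. When $|u|=\mu^{1/3}$, we therefore have $t=o(1)$ and, by \eqref{eq:local},
\[
\dot u=v\,\mathbf n^*+o(1),\qquad v=\sqrt{3-J_*}>1.
\]
While $|u|\ge\mu^{1/3}$, Jupiter's attraction is at most $\mu^{1/3}$. Hence the half orbit converges to the Kepler orbit with
\[
x(0)=P,\qquad y(0)=P^\perp+v\,\mathbf n^*,
\]
on every compact interval of positive times before this Kepler orbit meets a primary.

We claim that it never meets one. Indeed,
\[
|y(0)|^2=1+v^2+2vn^*_2>2,\qquad G=1+vn_2^*\ge1.
\]
So it is a nondegenerate hyperbola. It can return to the unit circle only once, at the end of an arc inside the unit disc. Along this arc the polar angle in the rotating frame has derivative $G/|x|^2-1>0$. Its total increase is less than that of the inertial polar angle, which is below $2\pi$. So the arc does not end at $P$.

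Thus the limit orbit enters $\cE^+$ with no further encounter. Far enough along the sequence, $|u|$ increases up to $\rho_0$, and afterwards the orbit stays a fixed distance from both primaries and enters $\cE^+$. This half orbit is escaping, a contradiction.

\noindent{\bf Collisions with the Sun.} Here the regularized equations are analytic also at $\mu=0$. So the orbits converge to a radial Kepler orbit with inertial energy $-J_*/2>0$, as long as that orbit avoids $P$. In the inertial frame it arrives and leaves along one ray. It crosses the unit circle at times $\pm t_1$, where
\[
0<t_1<\int_0^1\sqrt{r/2}\,dr<\pi.
\]
In the rotating frame the two crossing points differ by the angle $2t_1$, so at most one of them is $P$. Hence one half of the limit orbit enters $\cE^\pm$ without meeting Jupiter. The convergence of $\zeta(s)$ near $s=0$ is in $C^1$, so along the sequence the distance to the Sun is monotone on a fixed interval on each side of $s=0$. As before, this half orbit is eventually escaping, a contradiction.
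\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
Let $\cC$ be $\cC_\mu^\Jup$, or let it be $\cC_\mu^\Sun$ if $\cI\subset(-\infty,0)$. Suppose that $\cC$ is dense in a nonempty open set $\cO\subset\{J\in\cI\}$, and take $z\in\cC\cap\cO$.

Near $z$, the points outside a hypersurface have orbits that pass the primary without colliding. At this passage their distance to it has a local minimum in $(0,\rho_1)$. These points form a nonempty open set $\cO'\subset\cO$.

Take $z'\in\cC\cap\cO'$. Its collision comes after such a local minimum, so the backward half orbit of this collision is not escaping. By Lemma \ref{lem:half}, the forward half orbit is escaping. Thus the continued orbit of $z'$ enters $\cE^+$ after exactly one collision. The points near $z'$ outside a hypersurface then enter $\cE^+$ with no collision at all, and by Lemma \ref{lem:escape} they never collide afterwards. This contradicts the density of $\cC$ in $\cO$.

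The statement about $\cC_\mu$ follows because a union of two nowhere dense sets is nowhere dense.
\end{proof}

\appendix

\section{The Delaunay coordinates}\label{app:Del}

Suppose that $|y|^2/2-1/|x|=-1/(2L^2)$ with $L>0$, and that $G=x\wedge y$ satisfies $0<|G|<L$. The inertial Kepler orbit is then an ellipse with semimajor axis $L^2$ and eccentricity $e=\sqrt{1-G^2/L^2}$. Let $g$ be the polar angle of its perihelion in the rotating frame. Let $\ell$ be the mean anomaly, so that
\[
|x|=L^2(1-e\cos\mathfrak u),\qquad \ell=\mathfrak u-e\sin\mathfrak u,
\]
where the eccentric anomaly $\mathfrak u$ increases along the orbit. For either sign of $G$, the coordinates $(\ell,g,L,G)$ are analytic and symplectic. Adding a constant to $g$ rotates $(x,y)$ by that angle. The Kepler flow is $\dot\ell=L^{-3}$, $\dot g=-1$, $\dot L=\dot G=0$.

\section{Choice of the frequency: proof of Lemma \ref{lem:arith}}\label{app:freq}

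Put $Q=(4A\de)^{-1/2}\ge1$. Distinct fractions with denominators at most $Q$ are at least $Q^{-2}=4A\de$ apart. So there is an irrational $\om_*$ within $2A\de$ of $\om$ whose distance to all of them is at least $A\de$.

Let $p/q$ be the last convergent of $\om_*$ with $q\le Q$, and let $p'/N$ be the next one. Put $\kappa=|\om_*-p/q|\ge A\de$. The standard inequalities for convergents \cite{Kh} give
\[
\frac1{2N}<q\kappa<\frac1N,\qquad \Big|\om_*-\frac{p'}N\Big|<\frac1{N^2}.
\]
In particular $Q<N<1/(A\de)$.

Let $1\le k\le N/2$ and $m\in\Z$. If $m/k=p/q$, then $k\ge q$ and $|k\om_*-m|=k\kappa\ge q\kappa$. Otherwise, since $k\kappa\le1/(2q)$,
\[
|k\om_*-m|\ge\frac1q-k\kappa\ge\frac1{2q}\ge\max\Big\{k\kappa,\frac1{2N}\Big\}.
\]
This proves (a).

For $0\le j<N$, the points $jp'/N$ form a grid of step $1/N$ modulo $1$, and $|j\om_*-jp'/N|<1/N$. This proves (b). \qed

\section{Action-angle estimates: proof of Lemma \ref{lem:AA}}\label{app:AA}

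\noindent{\bf The period.} Let $m$ be the image of Lebesgue measure on $(g_-,g_+)$ under $U$. For large $w$ it has density $f(w)=\sum_{U(g)=w}1/|U'(g)|$, a sum of two terms. By Lemma \ref{lem:U}, both $1/U'$ and $U''/(U')^3$ are $O(\varrho)$ near $g_\pm$. So $|f(w)|+|f'(w)|\le Ce^{-cw}$. Now
\[
\frac{T(E)}{\sqrt2}=\int_{w\le E/2}(E-w)^{-1/2}\,dm(w)+\int_0^{E/2}s^{-1/2}f(E-s)\,ds.
\]
The second integral and its derivative in $E$ are exponentially small. So is the boundary term that arises on differentiating the first integral. By dominated convergence,
\begin{equation}\label{eq:T}
T(E)\sim\sqrt2\,(g_+-g_-)E^{-1/2},\qquad T'(E)\sim-\frac{T(E)}{2E}.
\end{equation}

\noindent{\bf The angle.} Fix $E_0$ so large that $|\nabla\cH|\ge1$ on $\{\cH\ge E_0\}$. Call a function on this set \emph{tame} if it and each of its derivatives are $O(e^{C\cH})$, with $C$ depending on the order. By Lemma \ref{lem:U}, $\cH$ is tame, and so are the components of $X$ and of $Y=\nabla\cH/|\nabla\cH|^2$.

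We have $X\cH=0$ and $Y\cH=1$. Hence $[X,Y]=\lambda X$ for a tame function $\lambda$. Since $\det(X,Y)=1$, the fields $\partial_g$ and $\partial_I$ are tame combinations of $X$ and $Y$.

Let $g_c$ be a minimum point of $U$. Let $\vartheta$ be the time along the flow of $X$, measured from the half line $\{g=g_c,\ I>0\}$. The field $Y$ is tangent to this half line, so $Y^j\vartheta=0$ on it for all $j\ge0$. From $X\vartheta=1$ and $XY=YX+\lambda X$ we get
\[
XY^j\vartheta=\lambda_j,\qquad \lambda_0=1,\qquad \lambda_{j+1}=Y\lambda_j+\lambda\lambda_j.
\]
Each $\lambda_j$ is tame. Integrating along the orbits of $X$ gives
\[
Y^j\vartheta=\int_0^\vartheta\lambda_j\,dt,\qquad T^{(j)}(\cH)=\oint\lambda_j\,dt.
\]
The periods are bounded, so these quantities are $O(e^{C\cH})$ for $|\vartheta|\le2T(\cH)$. So are the functions $X^iY^j\vartheta=X^{i-1}\lambda_j$ with $i\ge1$. Every derivative of $\vartheta$ is a tame combination of the $X^iY^j\vartheta$. Hence $\vartheta$ and $T(\cH)$ are tame, and by \eqref{eq:T} so is $1/T(\cH)$.

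Put $\theta=2\pi\vartheta/T(\cH)$. The bounds on $\Phi$ follow. By \eqref{eq:T}, $R$ increases with $\cH$, and its range on $\{E/2\le\cH\le5E\}$ tends to $[1/\sqrt2,\sqrt5]$. So $\Phi$ is a diffeomorphism onto an annulus containing $\T\times[1,2]$ in its interior. Finally,
\[
|\det D\Phi|=\frac{2\pi\,T(E)\,|T'(\cH)|}{T(\cH)^3}\asymp E^{-1/2}.
\]
The bounds on $\Phi^{-1}$ now follow from the chain rule. \qed

\begin{thebibliography}{GKZ}

\bibitem[Al]{Al} V.~M. Alekseev, Final motions in the three-body problem and symbolic dynamics, \emph{Uspekhi Mat. Nauk} 36 (1981), no.~4, 161--176.

\bibitem[BM]{BM} S.~V. Bolotin and R.~S. MacKay, Periodic and chaotic trajectories of the second species for the $n$-centre problem, \emph{Celestial Mech. Dynam. Astronom.} 77 (2000), 49--75.

\bibitem[Cha]{Cha} J. Chazy, Sur l'allure du mouvement dans le probl\`eme des trois corps quand le temps cro\^{\i}t ind\'efiniment, \emph{Ann. Sci. \'Ecole Norm. Sup.} 39 (1922), 29--130.

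\bibitem[CL]{CL} A. Chenciner and J. Llibre, A note on the existence of invariant punctured tori in the planar circular restricted three-body problem, \emph{Ergodic Theory Dynam. Systems} 8$^*$ (1988), 63--72.

\bibitem[CH]{CH} C.~J. Cohen and E.~C. Hubbard, Libration of the close approaches of Pluto to Neptune, \emph{Astron. J.} 70 (1965), 10--13.

\bibitem[Fe]{Fe} J. F\'ejoz, Averaging the planar three-body problem in the neighborhood of double inner collisions, \emph{J. Differential Equations} 175 (2001), 175--187.

\bibitem[FK]{FK} S. Fleischer and A. Knauf, Improbability of collisions in $n$-body systems, \emph{Arch. Ration. Mech. Anal.} 234 (2019), 1007--1039.

\bibitem[GKZ]{GKZ} M. Guardia, V. Kaloshin and J. Zhang, Asymptotic density of collision orbits in the restricted circular planar 3 body problem, \emph{Arch. Ration. Mech. Anal.} 233 (2019), 799--836; arXiv:1805.00800.

\bibitem[GLS]{GLS} M. Guardia, J. Lamas and T.~M. Seara, Second-species dynamics in the restricted planar circular three body problem: chaos, final motions and periodic orbits, arXiv:2512.20430.

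\bibitem[Kh]{Kh} A.~Ya. Khinchin, \emph{Continued Fractions}, University of Chicago Press, 1964.

\bibitem[LC]{LC} T. Levi-Civita, Sur la r\'egularisation du probl\`eme des trois corps, \emph{Acta Math.} 42 (1920), 99--144.

\bibitem[MG]{MG} S. Mar\`o and G.~F. Gronchi, Long term dynamics for the restricted $N$-body problem with mean motion resonances and crossing singularities, arXiv:1701.09106.

\bibitem[Mo]{Mo} J. Moser, On invariant curves of area-preserving mappings of an annulus, \emph{Nachr. Akad. Wiss. G\"ottingen Math.-Phys. Kl. II} (1962), 1--20.

\bibitem[Pa]{Pa} J. Paradela, Robustly transitive behavior in symplectic dynamics, arXiv:2605.15922.

\bibitem[Sa]{Sa} D.~G. Saari, Improbability of collisions in Newtonian gravitational systems, I and II, \emph{Trans. Amer. Math. Soc.} 162 (1971), 267--271, and 181 (1973), 351--368.

\bibitem[Vi]{Vi} D. Viswanath, Linear stability analysis of resonant periodic motions in the restricted three-body problem, arXiv:math/0508244.

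\bibitem[WM]{WM} X. Wang and R. Malhotra, Mean motion resonances at high eccentricities: the 2:1 and the 3:2 interior resonances, arXiv:1702.02137.

\end{thebibliography}
\end{document}
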